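\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}
\title{The sine kernel determinant on infinitely many large intervals\\ and Loewner's equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sine process describes the bulk eigenvalues of large Hermitian random matrices. We study the probability $F(rU)$ that it has no points in $rU$, where $U$ is a bounded open set with possibly infinitely many components. If $\R\setminus U$ is homogeneous in the sense of Carleson, we prove that
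\[
\log F(rU)=-Qr^2-\frac14\sum_j\log(1+rh_j)+O\Big(\sum_j\min(1,rh_j)\Big),
\]
where $h_j$ is the maximum of the Martin function on the $j$th component. We also prove that $-\log F(rU)-Qr^2$ is always comparable to $\sum_j\log(1+rh_j)$. Both estimates hold for all $r>0$, with constants independent of the number of components. The logarithmic term of the finite-interval theory is thus replaced by new growth laws, such as $\log^2r$ or $r^D$ with $0<D<1$. For sparse sets we obtain the asymptotics up to $o(1)$, with almost periodic oscillations given by a limit of $\theta$-functions of growing genus. The proofs rest on an exact monotonicity formula along a Loewner flow and on a priori estimates for a Riemann--Hilbert problem. They use no parametrices.
\end{abstract}

\section{Introduction}
Let $U\subset\R$ be a bounded open set, and consider the Fredholm determinant
\begin{equation}\label{F}
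F(U)=\det(1-\mathcal K|_U),\qquad K(x,y)=\frac{\sin(x-y)}{\pi(x-y)},
\end{equation}
where $\mathcal K$ is the integral operator with kernel $K$. This is the probability that the sine process leaves $U$ empty. We determine the behavior of $F(rU)$ as $r\to+\infty$ without assuming that $U$ has finitely many components.

\paragraph{Known results for finitely many intervals.}
For one interval, put $\psi(s)=\log F((-s,s))+s^2/2$. Then $\psi(s)=O(s)$ as $s\to0$, and
\begin{equation}\label{dyson}
\psi(s)=-\tfrac14\log s+\tfrac1{12}\log2+3\zeta'(-1)+o(1),\qquad s\to+\infty.
\end{equation}
This formula was found by Dyson \cite{Dy}, and its constant was proved in \cite{Kr,Eh}. For $n$ intervals, Widom \cite{Wi} obtained the leading term. Deift, Its and Zhou \cite{DIZ} then proved that
\begin{equation}\label{DIZ}
\frac d{dr}\log F(rU)=-2Qr+\frac d{dr}\log\theta(rV)+O(r^{-1}),
\end{equation}
where $Q>0$, $\theta$ is a Riemann $\theta$-function of genus $n-1$, and $V\in\R^{n-1}$. On integration, the remainder produces a logarithmic term. For $n=2$, Fahs and Krasovsky \cite{FK2} found its coefficient and the constant term. Blackstone, Charlier and Lenells \cite{BCL} treated the Bessel kernel in any finite genus and evaluated the logarithmic coefficient under an ergodicity assumption. Their method was carried over in \cite{XZZ} to a family of kernels that contains \eqref{F}.

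These results point to a contribution $-\frac14\log r$ from each interval, so the form of the answer must change when $n=\infty$. Their proofs place a local parametrix at every endpoint, and they apply only once every interval is long. If $U$ has infinitely many components, this never happens. We know of no earlier result on the second term in that case, and of none that is uniform in $n$.

\paragraph{Statement of results.}
Let $I_1,I_2,\dots$ be the components of $U$, and let $E=\R\setminus U$. We always assume that $E$ is regular for the Dirichlet problem in $\C\setminus E$. The Martin function $M$ is continuous on $\C$, positive and harmonic off $E$, zero on $E$, and equal to $|\im z|+o(1)$ at infinity. Define
\begin{equation}\label{k}
k(z)=z+\frac1\pi\int_U\frac{M(x)\,dx}{x-z},\qquad Q=\frac1\pi\int_UM(x)\,dx .
\end{equation}
Then $\im k=M$ in the upper half-plane $\C_+$. It is classical \cite{MO,EY} that $k$ maps $\C_+$ conformally onto a \emph{comb}
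\[
\Pi=\C_+\setminus\bigcup_j\,(u_j,u_j+ih_j].
\]
The map $k$ is continuous up to $\R$. It sends $E$ onto $\R$ and $I_j$ onto the $j$th slit, and
\[
h_j=\max_{I_j}M=M(c_j),
\]
where $c_j$ is the only critical point of $M$ in $I_j$. Conversely, every comb with bounded, distinct base points $u_j$ and with $h_j\to0$ arises from exactly one such set $U$.

We order the slits so that $h_1\ge h_2\ge\cdots$, and set
\[
\delta_1=\infty,\qquad \delta_j=\min_{i<j}|u_i-u_j|\quad(j\ge2).
\]
The set $rU$ has comb $r\Pi$ and constant $Qr^2$. For finitely many intervals, $k$ is a hyperelliptic integral and $Q$ is the constant in \eqref{DIZ}. Our subject is the remainder
\[
R(\Pi)=\log F(U)+Q,\qquad\text{so that}\qquad \log F(rU)=-Qr^2+R(r\Pi).
\]
For a single slit of height $s$, we have $R=\psi(s)$. A \emph{subcomb} of $\Pi$ is a comb obtained by shortening or deleting slits.

\begin{theorem}[The general case]\label{thm1}
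If $\Pi'$ is a subcomb of $\Pi$, then $R(\Pi)\le R(\Pi')\le0$. In particular, $F(rU)\le e^{-Qr^2}$ for all $r>0$.
\end{theorem}

Following Carleson \cite{Ca}, we call $E$ \emph{$\varepsilon$-homogeneous} if
\[
|E\cap(x-y,x+y)|\ge\varepsilon y\qquad\text{for all }x\in E,\ y>0.
\]
Such sets are regular. This is the standard class in the spectral theory of infinite-gap operators \cite{SY,PY}. It contains the complement of every finite union of intervals with disjoint closures, as well as sets that contain Cantor sets of positive measure. Our main result is the following.

\begin{theorem}[The homogeneous case]\label{thm2}
Let $E$ be $\varepsilon$-homogeneous. There is a constant $C$, depending only on $\varepsilon$, such that for all $r>0$,
\begin{gather}
C^{-1}\sum_j\log(1+rh_j)\le-R(r\Pi)\le C\sum_j\log(1+rh_j),\label{two}\\
\Big|R(r\Pi)-\sum_j\psi(rh_j)\Big|\le C\sum_j\min\big\{rh_j,(h_j/\delta_j)^{1/2}\big\},\label{comp}\\
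\Big|\log F(rU)+Qr^2+\frac14\sum_j\log(1+rh_j)\Big|\le C\sum_j\min(1,rh_j).\label{main}
\end{gather}
\end{theorem}

\begin{remark}
Let $S(r)=\sum_j\log(1+rh_j)$, which is finite by \eqref{two}. The error in \eqref{main} is comparable to $rS'(r)$. Hence $R(r\Pi)\sim-\frac14S(r)$ whenever $S$ is slowly varying. In all cases, \eqref{two} gives the exact order of the second term. Since $h_j\ge|I_j|/2$, that term grows faster than $\log r$ as soon as $U$ has infinitely many components.
\end{remark}

\begin{theorem}[The sparse case]\label{thm3}
Let $E$ be homogeneous, and assume that $\sum_j(h_j/\delta_j)^{1/2}<\infty$. Then there is a uniformly almost periodic function $\Theta$ such that
\[
\log F(rU)=-Qr^2+\sum_j\psi(rh_j)+\Theta(r)+o(1),\qquad r\to+\infty.
\]
Moreover, let $\theta_n(rV_n)$ be the function in \eqref{DIZ} for the comb formed by the first $n$ slits. There are constants $C_n$ such that $\log\theta_n(rV_n)+C_n\to\Theta(r)$ uniformly on $\R$.
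\end{theorem}

No Diophantine or ergodic condition is imposed on the frequencies. The next corollary gives three growth laws that do not occur in finite genus. Appendix \ref{app} shows that the hypotheses of the corollary and of Theorem \ref{thm3} are met by sets with infinitely many components.

\begin{corollary}[New second terms]\label{cor}
Let $E$ be homogeneous, and let $r\to+\infty$.
\begin{enumerate}
\item[(a)] If $h_j\asymp q^j$ with $0<q<1$, then
\[
\log F(rU)=-Qr^2-\frac{\log^2r}{8\log(1/q)}+O(\log r).
\]
\item[(b)] If $h_j\sim aj^{-1/D}$ with $0<D<1$, and $h_j/\delta_j\to0$, then
\[
\log F(rU)=-Qr^2+(ar)^D\,D\int_0^\infty\frac{\psi(s)}{s^{1+D}}\,ds+o(r^D).
\]
\item[(c)] Suppose that $\Pi$ has one slit at the midpoint of each interval $J$ removed in the construction of the middle-third Cantor set, of height $|J|/8$. Let $D=\log2/\log3$. Then there are $\gamma>0$ and a positive, continuous, $\log3$-periodic function $G$ such that
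\[
\log F(rU)=-Qr^2-r^DG(\log r)+O(r^{D-\gamma}).
\]
\end{enumerate}
\end{corollary}

\begin{remark}
For symmetric $U$, the determinant \eqref{F} is the product of the Bessel determinants of orders $\pm\frac12$ on $\{x^2:x\in U\}$. We do not treat other orders. We also do not evaluate the constants $C_n$, nor decide whether $G$ is constant. Homogeneity excludes intervals that nearly merge, a regime studied for two intervals in \cite{FK1}.
\end{remark}

\paragraph{Related work.}
For orthogonal polynomials on homogeneous sets, the Szeg\H o asymptotics of Peherstorfer and Yuditskii \cite{PY} control ratios of consecutive Hankel determinants. Summing them leaves an error $o(N)$ in the logarithm of the determinant of size $N$. This corresponds to $o(r)$ here, which hides all the terms found above. The bare inequality $F\le e^{-Q}$ is a close relative of the non-asymptotic form of the strong Szeg\H o theorem \cite{Si}. We need the monotonicity behind it.

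Several ingredients come from earlier work. Formula \eqref{JMMS} below is due to Jimbo, Miwa, M\^ori and Sato \cite{JMMS}. Variations of the slit heights of a comb are classical, see for example \cite{KK}. Lemma \ref{emb} is a version of the Hardy space estimates of Jones and Marshall \cite{JM} and Zinsmeister \cite{Zi}, and Lemma \ref{decay} uses the hole-filling device of elliptic regularity theory. The idea of deforming the intervals and comparing with separated ones appears in \cite{FK2,KM}.

The new step is to grow one slit at a time while the base points stay fixed. The phases of the oscillations then do not move, and the derivative of $R$ becomes minus a sum of squares, with no large terms left to cancel. Estimates of bounded or small \emph{relative} error therefore suffice, and we prove these uniformly in the genus.

\paragraph{Overview of the paper.}
Section \ref{s2} introduces a Riemann--Hilbert (RH) problem and derives the differential identity. Section \ref{s3} shows that homogeneity passes to subcombs. Section \ref{s4} contains the a priori estimates, and Section \ref{s5} shows that distant slits have little effect on the derivative of $R$. The theorems are proved in Section \ref{s6}. We use standard facts on Hardy spaces \cite{Ga} and on conformal maps \cite{La}.

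\section{Differential identity for $F$}\label{s2}
Let $\Pi$ have finitely many slits. Let $PW$ be the space of entire functions of exponential type at most $1$ that belong to $L^2(\R)$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ always refer to $L^2(E)$. On $PW$ this norm is equivalent to that of $L^2(\R)$, because $\mathcal K|_U$ is compact and $1$ is not an eigenvalue. Let $K_E$ be the reproducing kernel of $(PW,\|\cdot\|)$. Differentiating $\tr\log(1-\mathcal K1_U\mathcal K)$ with respect to an endpoint $e$ gives
\begin{equation}\label{res}
\partial_e\log F=\pm K_E(e,e),
\end{equation}
with the plus sign at left endpoints of $U$ and the minus sign at right endpoints.

Fix $c\in U$, and let $p\in PW$ be the orthogonal projection of $1/(x-c)$ onto $PW$. Write $\mathcal Cf(z)=\int_Ef(x)(x-z)^{-1}dx$, and define
\[
f_1=\frac1{z-c}-p,\qquad f_2=K_E(\cdot,c),\qquad f_1^*=\mathcal Cf_1,\qquad f_2^*=\mathcal Cf_2+\frac1{z-c}.
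\]
These four functions are real on $U\setminus\{c\}$. The goal of this section is the following identity.

\begin{proposition}\label{diff}
Take $c=c_j$. With the base points and the other heights fixed,
\begin{equation}\label{diffid}
\frac{\partial R}{\partial h_j}=-\frac{T}{|M''(c)|},\qquad T=p(c)^2+\|f_1\|^2\|f_2\|^2,
\end{equation}
where $M''$ is the second derivative along $\R$.
\end{proposition}

Let $w\notin E\cup\{c\}$, and let $g$ be entire with $(g(z)-g(w))/(z-w)\in PW$. Pairing this quotient with $f_1$ and with $f_2$ gives
\begin{equation}\label{mult}
g(w)f_1^*(w)=\mathcal C(gf_1)(w),\qquad g(w)f_2^*(w)=\mathcal C(gf_2)(w)+\frac{g(c)}{w-c}.
\end{equation}
From now on $f$ denotes either $f_1$ or $f_2$. Take $g=e^{-iz}$ in \eqref{mult}, and recall that $k(z)-z$ is bounded. We find that for every $L>0$,
\begin{equation}\label{GL}
G_L:=\frac{z-c}{z-c+iL}\,fe^{ik}\in H^2(\C_+),\qquad
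G_L^*:=\frac{z-c}{z-c+iL}\,f^*e^{-ik}\in H^2(\C_+).
\end{equation}
Define
\[
\Psi(z)=(z-c)\begin{pmatrix}f_1(z)&f_1^*(z)\\ f_2(z)&f_2^*(z)\end{pmatrix}.
\]

\subsubsection*{RH problem for $\Psi$}
\begin{enumerate}
\item[(a)] $\Psi$ is analytic in $\C\setminus E$, with at most logarithmic singularities at the endpoints of $U$.
\item[(b)] $\Psi_+=\Psi_-\left(\begin{smallmatrix}1&2\pi i\\0&1\end{smallmatrix}\right)$ in the interior of $E$.
\item[(c)] The entries of $\Psi(z)e^{\pm iz\sigma_3}/(z\pm i)$ belong to $H^2(\C_\pm)$, where $\sigma_3=\operatorname{diag}(1,-1)$.
\item[(d)] $\Psi(c)=I$ and $\Psi'(c)=\begin{pmatrix}-p(c)&\|f_1\|^2\\ \|f_2\|^2&p(c)\end{pmatrix}$.
\end{enumerate}
Property (d) follows from $f_1^*(c)=\|f_1\|^2$, $f_2(c)=\|f_2\|^2$ and $\mathcal Cf_2(c)=p(c)$.

We use a simple form of Liouville's theorem. Suppose that $g$ is analytic for large $|z|$, and that $g/(z\pm i)\in H^2(\C_\pm)$ or $g/(z\pm i)^2\in H^1(\C_\pm)$. Then $g$ is bounded at infinity. Indeed, area means give polynomial growth, and integrability on $\R$ excludes a pole. In particular $\det\Psi\equiv1$.

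\begin{proof}[Proof of Proposition \ref{diff}]
Let $(\phi_1,\phi_2)^t$ be the first column of $\Psi$, and let $w\in U\setminus\{c\}$. Apply \eqref{mult} to $(z-c)g$ with $g\in PW$. Since $\det\Psi=1$, we see that the function
\[
z\mapsto\frac{\phi_1(w)\phi_2(z)-\phi_2(w)\phi_1(z)}{z-w},
\]
which lies in $PW$, reproduces $g(w)$. Hence $K_E(x,x)=\phi_1\phi_2'-\phi_1'\phi_2$ for all real $x$.

The function $T(z)=\frac12\tr(\Psi'\Psi^{-1})^2$ has no jump, and $T(c)=T$ by (d). Near an endpoint $e$,
\[
\Psi=H\begin{pmatrix}1&\pm\log(\pm(z-e))\\0&1\end{pmatrix},
\]
with $H$ analytic and with the signs of \eqref{res}. So $T(z)$ has a simple pole at $e$, with residue $\pm(H^{-1}H')_{21}(e)=\pm K_E(e,e)$.

To study infinity, let
\[
\Psi_0=\begin{pmatrix}e^{iz}&2\pi ie^{iz}\\e^{-iz}&0\end{pmatrix}\text{ in }\C_+,\qquad
\Psi_0=\begin{pmatrix}e^{iz}&0\\e^{-iz}&-2\pi ie^{-iz}\end{pmatrix}\text{ in }\C_-.
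\]
Then $Y=\Psi\Psi_0^{-1}$ has no jump for large $|z|$. By (c) it is analytic at infinity, and its determinant is a nonzero constant. Since $\Psi'\Psi^{-1}=Y'Y^{-1}+iY\sigma_3Y^{-1}$, we get $T(\infty)=-1$. Therefore
\begin{equation}\label{JMMS}
T(z)=-1+\sum_e\frac{\partial_e\log F}{z-e}.
\end{equation}

Now grow the $j$th slit. Since $k^{-1}(w)=w+Q/w+O(w^{-2})$, the number $Q$ is the half-plane capacity of the slits, and we use it as time. The chordal Loewner equation \cite[Section 4.1]{La} reads
\[
\partial_Qk^{-1}=\frac1{k^{-1}-c},\qquad c=c_j .
\]
It also holds at the two sides of each base point, so every endpoint moves by $\partial_Qe=1/(e-c)$. By \eqref{JMMS},
\[
\partial_QR=1+\sum_e\frac{\partial_e\log F}{e-c}=-T(c).
\]
Finally, $k$ continues analytically across $I_j$, where $k=u_j+iM$, and $\partial_Qk(z)=-k'(z)/(z-c)$. As $k'(c)=0$, the critical value $u_j+ih_j$ has derivative $-k''(c)=-iM''(c)$. Thus $\partial_Qh_j=|M''(c)|$.
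\end{proof}

The right-hand side of \eqref{diffid} is continuous in the heights, so $R$ is $C^1$ where all heights are positive. The next lemma handles vanishing heights and infinite combs. For $w\in\Pi$, let $\omega_\Pi(w)$ be the probability that Brownian motion started at $w$ reaches $\R$ before it touches a slit. By conformal invariance,
\begin{equation}\label{omega}
\omega_\Pi(k(z))=\omega_E(z):=\frac1\pi\int_E\frac{\im z}{|x-z|^2}\,dx.
\end{equation}
Let $\Pi^{(n)}$ be the comb formed by the first $n$ slits of $\Pi$.

\begin{lemma}\label{cont}
For a fixed finite set of base points, $R$ is continuous in $(h_1,\dots,h_n)\in[0,\infty)^n$. For every comb, $R(\Pi^{(n)})\to R(\Pi)$.
\end{lemma}
\begin{proof}
In both cases we have a sequence $\Pi_\nu$ that converges to $\Pi$ in the sense of Carath\'eodory, with uniformly bounded slits. Thus $k_\nu\to k$ locally uniformly, $Q_\nu\to Q$, and the sets $U_\nu$ stay in a bounded interval.

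Also $\omega_{\Pi_\nu}\to\omega_\Pi$. In the first case this holds because Brownian motion almost surely misses the tips and the base points. In the second it follows by monotone convergence. By \eqref{omega}, $1_{U_\nu}\to1_U$ weakly. These are indicator functions, so they converge in $L^1$. Hence $\mathcal K1_{U_\nu}\mathcal K\to\mathcal K1_U\mathcal K$ in trace norm, and $F(U_\nu)\to F(U)>0$.
\end{proof}

\section{Combs of homogeneous sets}\label{s3}
We call $\Pi$ \emph{$\kappa$-open} if all but countably many real points can be joined to $\infty$ by a simple curve in $\Pi$ on which $\omega_\Pi\ge\kappa$. Shortening slits increases $\omega_\Pi$. So dilations and subcombs of a $\kappa$-open comb are $\kappa$-open.

\begin{lemma}\label{open}
\begin{enumerate}
\item[(a)] If $E$ is $\varepsilon$-homogeneous, then $\Pi$ is $\frac\varepsilon{2\pi}$-open.
\item[(b)] If $\Pi$ is $\kappa$-open, then $E$ is $\frac{\kappa^2}4$-homogeneous.
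\item[(c)] If $\Pi$ is $\kappa$-open, then $\min(h_i,h_j)\le C(\kappa)|u_i-u_j|$ for $i\ne j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $x\in E$ we have $\omega_E(x+iy)\ge\varepsilon/2\pi$. Use the curves $y\mapsto k(x+iy)$.

(b) Pulling the curves back by $k$, we obtain a dense set of points $x\in E$ that are joined to $\infty$ by a curve on which $\omega_E\ge\kappa$. Such a curve either contains $x+iy$ or separates it from one of the half-lines $(-\infty,x)$ and $(x,\infty)$. Each half-line has harmonic measure $\frac12$ at $x+iy$. Hence $\omega_E(x+iy)\ge\kappa/2$.

Put $A=8/(\pi\kappa)$. The part of $\R$ at distance more than $Ay$ from $x$ has harmonic measure at most $\kappa/4$. So $|E\cap(x-Ay,x+Ay)|\ge\pi\kappa y/4\ge\frac{\kappa^2}4Ay$. This inequality extends to all $x\in E$ by continuity.

(c) Put $h=\min(h_i,h_j)$ and $\delta=|u_i-u_j|$. A curve from a point between $u_i$ and $u_j$ to $\infty$ passes through height $h/2$ between the two slits. At such a point $\omega_\Pi\le Ce^{-\pi h/2\delta}$.
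\end{proof}

From here to the end of Section \ref{s5}, $\Pi$ is a finite $\kappa$-open comb. The constants implied by $\lesssim$ and $\asymp$ depend only on $\kappa$. We fix one slit and write
\[
u=u_j,\qquad h=h_j,\qquad c=c_j,\qquad \rho=\dist(c,E).
\]
Let $\mu$ be the positive measure $d\re k$ on $\R$. The Poisson formula and \eqref{k} give
\begin{equation}\label{mono}
\partial_yM(x+iy)=\frac1\pi\int\frac{y\,d\mu(x')}{(x-x')^2+y^2}>0,\qquad
y\mapsto\frac{M(x+iy)}y\ \text{ is decreasing}.
\end{equation}
By Harnack's inequality in the disk $B(c,\rho)$,
\begin{equation}\label{six}
M(c+i\rho)\le2M(c+i\rho/2)\le6h .
\end{equation}

\begin{lemma}\label{tip}
We have $|M''(c)|\asymp h/\rho^2$. If no slit is taller than $h$, then $\rho\asymp h$.
\end{lemma}
\begin{proof}
The upper bound on $|M''(c)|$ holds because $M$ is positive and harmonic in $B(c,\rho)$.

By Lemma \ref{open}(c), there is $\beta=\beta(\kappa)\in(0,\frac12)$ such that $B(u+ih,\beta h)$ meets no other slit. The map $\zeta\mapsto k^{-1}(u+ih-i\zeta^2)$ is univalent in the upper half of the disk $|\zeta|<\sqrt{\beta h}$. By reflection it extends to a univalent map of the whole disk into $\C\setminus E$. It sends $0$ to $c$, and its derivative there has modulus $(2/|M''(c)|)^{1/2}$. Koebe's one-quarter theorem gives $|M''(c)|\ge\beta h/8\rho^2$.

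If no slit is taller than $h$, then $|\im z|\le M(z)\le|\im z|+h$. So $\rho\le6h$ by \eqref{six}. Let $z_0$ be the image of $\zeta=\frac i2\sqrt{\beta h}$. Koebe's growth theorem gives $|z_0-c|\lesssim\rho$, while $\im z_0\ge M(z_0)-h=\beta h/4$. Hence $\rho\gtrsim h$.
\end{proof}

\section{A priori estimates for $\Psi$}\label{s4}
We write $\|G\|_2$ for the norm of $G\in H^2(\C_+)$. Recall that
\begin{equation}\label{hardy}
\int_\R|G(x+iy)|^2dx\le\|G\|_2^2,\qquad y|G(c+iy)|^2\lesssim\|G\|_2^2,\qquad
\int_0^\infty|G(c+iy)|^2dy\lesssim\|G\|_2^2 .
\end{equation}

\begin{lemma}\label{emb}
Let $L\ge\rho$, and let $g$ be analytic in $\C\setminus E$ and real on $U$. Suppose that, for one choice of the sign, $G=ge^{\pm ik}/(z-c+iL)$ belongs to $H^2(\C_+)$. Then $\|G\|_2\lesssim\|G\|_{L^2(E)}$.
\end{lemma}
\begin{proof}
Let $v=|G|$, extended to $\C_-$ by symmetry. Fix $x\in U$, and put $\rho_x=\dist(x,E)\le|x-c|+L$. In the disk $B(x,\rho_x/4)$, the function $\log(|g|e^{\mp M})$ is subharmonic, and the denominator of $v$ varies by a bounded factor. Apply the area mean value inequality in this disk, and then the Poisson inequality for $\log|G|$. This gives
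\[
\log v(x)\le C+\int_\R\log v(x')\,P_x(x')\,dx',\qquad P_x(x')\asymp\frac{\rho_x}{\rho_x^2+(x-x')^2},
\]
where $P_x$ is an average of Poisson kernels and so has integral $1$.

By homogeneity, $a:=\int_EP_x\ge a_0(\kappa)>0$. Apply Jensen's inequality on $E$ and on $U$ separately. With $\mathcal M$ the Hardy--Littlewood maximal operator,
\[
v(x)\lesssim\mathcal M(v1_E)(x)^{a}\,\mathcal Mv(x)^{1-a}\le\mathcal M(v1_E)(x)^{a_0}\,\mathcal Mv(x)^{1-a_0}.
\]
H\"older's inequality and the maximal theorem give $\|G\|_2\lesssim\|G\|_{L^2(E)}^{a_0}\|G\|_2^{1-a_0}$. Since $\|G\|_2$ is finite, the lemma follows.
\end{proof}

For $f\in\{f_1,f_2\}$, define the tails
\[
t(L)=\int_E\frac{(x-c)^2f(x)^2}{(x-c)^2+L^2}\,dx,\qquad
t^*(L)=\int_E\frac{(x-c)^2|f^*_+(x)|^2}{(x-c)^2+L^2}\,dx .
\]
For $L\ge\rho$, Lemma \ref{emb} applies to the functions \eqref{GL} and gives
\begin{equation}\label{norms}
\|G_L\|_2^2\lesssim t(L),\qquad\|G_L^*\|_2^2\lesssim t^*(L).
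\end{equation}
Consequently, on any annulus $\mathcal A$ on which $|z-c|\asymp L$,
\begin{equation}\label{area}
\iint_{\mathcal A}|f|^2e^{-2M}\,dA\lesssim L\,t(L),\qquad
\iint_{\mathcal A}|f^*|^2e^{2M}\,dA\lesssim L\,t^*(L).
\end{equation}

\begin{lemma}\label{decay}
There are $C_0\ge1$ and $\gamma\in(0,\frac12]$, depending only on $\kappa$, with the following property. Let
\[
\ell=\min\{L\ge\rho:\ M(c+iL)\ge C_0\}.
\]
Then
\begin{equation}\label{tail}
t(L)+t^*(L)\lesssim(\ell/L)^{2\gamma}\|f\|^2\qquad\text{for }L\ge\ell .
\end{equation}
If $\Pi$ has only one slit, one may take $\gamma=\frac12$.
\end{lemma}
\begin{proof}
Let $w=c+iL$ with $L\ge\rho$. By partial fractions,
\[
\frac{z-c}{z-\bar w}f^*(z)=\mathcal C\Big(\frac{x-c}{x-\bar w}f\Big)(z)+\frac{(\bar w-c)f^*(\bar w)}{z-\bar w}.
\]
Taking $L^2$ norms on $E$ gives $t^*(L)^{1/2}\le2\pi t(L)^{1/2}+\sqrt{\pi L}\,|f^*(w)|$. By \eqref{hardy} and \eqref{norms},
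\begin{equation}\label{point}
\sqrt L\,|f^*(w)|\lesssim e^{-M(w)}t^*(L)^{1/2}.
\end{equation}
If $C_0$ is large enough, this term can be absorbed. We obtain
\begin{equation}\label{tt}
t^*(L)\lesssim t(L)\le\|f\|^2\qquad\text{for }L\ge\ell.
\end{equation}

Next take $g=(z-c)f$ in \eqref{mult}. For both choices of $f$,
\[
\int_E\frac{(x-c)f(x)^2}{x-w}\,dx=(w-c)f(w)f^*(w).
\]
The real part of the left-hand side is $t(L)$. Hence $t(L)/L\le|ff^*(c+iL)|$. For $L\ge L_0\ge\ell$, this is at most $4|G_{L_0}G^*_{L_0}(c+iL)|$. By \eqref{hardy}, \eqref{norms} and \eqref{tt},
\[
\Lambda(L_0):=\int_{L_0}^\infty t(L)\frac{dL}L\le C_1t(L_0)=-C_1L_0\Lambda'(L_0),
\]
where $C_1=C_1(\kappa)\ge1$. Thus $\Lambda(L)\le C_1(\ell/L)^{1/C_1}\|f\|^2$. Since $t$ is decreasing, $t(2L)\log2\le\Lambda(L)$. This proves \eqref{tail}.

For one slit, we may take $U=(-h,h)$, $c=0$ and $k=\sqrt{z^2-h^2}$. The function $g=zf^*e^{-ik}$ continues from $\C_+$ across $E$ to $\C\setminus[-h,h]$. In $\C_-$ it equals $z(f^*+2\pi if)e^{-ik}$, and there $|e^{-ik}|=e^{-M}$. By \eqref{area}, \eqref{tt} and area means, $|g(z)|\lesssim|z|^{1/2}\|f\|$ for $|z|\ge2\ell$. So $g$ is analytic at infinity, and the maximum principle gives $|g|\lesssim\ell^{1/2}\|f\|$ for $|z|\ge2\ell$. On $E$ we have $\pi|xf(x)|\le|g(x)|$, because $\im f_+^*=\pi f$. Therefore $t(L)\lesssim(\ell/L)\|f\|^2$.
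\end{proof}

By \eqref{six} and the definition of $\ell$,
\begin{equation}\label{Ml}
C_0\le M(c+i\ell)\le\max(C_0,6h).
\end{equation}

\begin{proposition}\label{size}
We have
\begin{equation}\label{upper}
0<-\frac{\partial R}{\partial h_j}\lesssim\frac1{1+h}.
\end{equation}
If no slit is taller than $h$, then also $-\partial R/\partial h_j\gtrsim1/(1+h)$. Moreover,
\begin{equation}\label{fsize}
\|f_1\|^2\asymp e^{-2h}/\rho,\qquad\|f_2\|^2\asymp e^{2h}/\ell .
\end{equation}
\end{proposition}
\begin{proof}
Use \eqref{norms} with $L=\rho$, and take area means of subharmonic functions in $B(c,\rho)$. For $|z-c|\le\rho/2$ we get
\begin{equation}\label{disk}
|(z-c)f|e^{-M}\lesssim\rho^{1/2}\|f\|,\qquad|(z-c)f^*|e^{M}\lesssim\rho^{1/2}t^*(\rho)^{1/2}.
\end{equation}

\emph{The function $f_1$.} At $z=c$ we have $(z-c)f_1=1$, so $\|f_1\|^2\gtrsim e^{-2h}/\rho$. Since $f_1^*=\mathcal Cf_1$, we have $t^*(\rho)\lesssim\|f_1\|^2$. The maximum principle for $|f_1^*|e^M$ on $B(c,\rho/2)$ then gives
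\[
\|f_1\|^2e^h=f_1^*(c)e^h\lesssim\rho^{-1/2}\|f_1\|.
\]
This proves the first half of \eqref{fsize}.

\emph{The case $h\ge C_0$.} Here $\ell=\rho$. The maximum principle for $|f_2|e^{-M}$ gives $\|f_2\|^2e^{-h}\lesssim\rho^{-1/2}\|f_2\|$. At $z=c$ we have $(z-c)f_2^*=1$, so \eqref{disk} and \eqref{tt} give $e^h\lesssim\rho^{1/2}\|f_2\|$. This proves the second half of \eqref{fsize}.

The function $(z-c)f_1e^{ik}$ continues analytically to $B(c,\rho)$, with modulus $|(z-c)f_1|e^{-M}$. Since $k'(c)=0$, its derivative at $c$ is $-p(c)e^{ik(c)}$. Cauchy's estimate and \eqref{disk} give $|p(c)|\lesssim1/\rho$.

\emph{The case $h<C_0$.} By \eqref{mono}, \eqref{Ml} and Harnack's inequality, $M\lesssim1$ on $B(c,2\ell)$. The mean value property and \eqref{area} give $f_2(c)^2\lesssim\|f_2\|^2/\ell$. That is, $\|f_2\|^2\lesssim1/\ell$.

For the reverse bound, evaluate $1/(w-c)=f_2^*(w)-\mathcal Cf_2(w)$ at $w=c+i\ell$. Both terms on the right are $\lesssim\ell^{-1/2}\|f_2\|$, by \eqref{point}, \eqref{tt} and the Cauchy--Schwarz inequality. So $\|f_2\|^2\gtrsim1/\ell$. Finally, $|p(c)|=|\langle1/(x-c),f_2\rangle|\le(2/\rho)^{1/2}\|f_2\|$.

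\emph{Conclusion.} In both cases $T\asymp1/(\rho\ell)$. By Proposition \ref{diff} and Lemma \ref{tip},
\[
-\frac{\partial R}{\partial h_j}\asymp\frac\rho{\ell h}.
\]
If $h\ge C_0$, the right-hand side is $1/h$. If $h<C_0$, then $\rho/\ell\le M(c+i\rho)/M(c+i\ell)\lesssim h$ by \eqref{mono} and \eqref{six}. This proves \eqref{upper}.

If no slit is taller than $h$, then $\rho\asymp h$. Also $\ell\le\max(\rho,C_0)$, because $M\ge|\im z|$. This gives the lower bound.
\end{proof}

\section{Locality}\label{s5}
\begin{proposition}\label{local}
Let $\tilde\Pi$ be obtained from $\Pi$ by deleting slits whose base points lie at distance at least $\Delta$ from $u$. Then
\[
\Big|\frac{\partial R}{\partial h_j}(\Pi)-\frac{\partial R}{\partial h_j}(\tilde\Pi)\Big|\lesssim\frac1{1+h}\Big(\frac{1+h}\Delta\Big)^{\gamma}.
\]
If only the $j$th slit remains, this holds with $\gamma=\frac12$.
\end{proposition}
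\begin{proof}
By \eqref{upper}, we may assume that $\eta:=(1+h)/\Delta$ is smaller than a constant depending only on $\kappa$. We mark objects attached to $\tilde\Pi$ with a tilde.

Let $4L$ be the distance from $c$ to the nearest component of $U$ whose slit is deleted. The map $\Phi=\tilde k^{-1}\circ k:\C_+\to\C_+$ is univalent and is real on $(c-4L,c+4L)$. So it extends univalently to $B(c,4L)$. On that interval it is increasing, and it sends $E$ into $\tilde E$ and $U$ into $\tilde U$. Moreover $\Phi(c)=\tilde c$ and $\tilde M\circ\Phi=M$. Put $\lambda=\Phi'(c)$ and $\tilde L=\lambda L$. Since $\tilde M'(\tilde c)=0$,
\begin{equation}\label{Mpp}
M''(c)=\lambda^2\tilde M''(\tilde c).
\end{equation}

We first show that $L$ and $\tilde L$ are large. We have $\mu([c-4L,c+4L])\ge\Delta$. By \eqref{mono},
\[
4M(c+iL)\ge M(c+4iL)\ge4L\,\partial_yM(c+4iL)\ge\frac\Delta{2\pi}.
\]
By Koebe's theorems, $\Phi(c+iL)$ lies at bounded hyperbolic distance from $\tilde c+i\tilde L$ in $\C_+$. Hence $\tilde M(\tilde c+i\tilde L)\gtrsim\Delta$ as well. Now \eqref{mono} and \eqref{Ml} give
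\[
\ell/L\lesssim\eta,\qquad\tilde\ell/\tilde L\lesssim\eta.
\]

Consider
\[
Z(z)=\Psi(z)\,\tilde\Psi(\Phi(z))^{-1}.
\]
The two factors have the same constant jump and at most logarithmic singularities. So $Z$ is analytic in $B(c,4L)$, and
\[
Z'(c)=\Psi'(c)-\lambda\tilde\Psi'(\tilde c).
\]
For $a,b\in\{1,2\}$, its entries are
\[
Z_{a,3-b}=\pm(z-c)(\Phi-\tilde c)\big(f_a\cdot\tilde f_b^*\circ\Phi-f_a^*\cdot\tilde f_b\circ\Phi\big).
\]
In each product, the growing factor $e^M$ is matched by the decaying factor $e^{-M}$.

On $\mathcal A=\{L<|z-c|<2L\}$, Koebe's distortion theorem gives $|\Phi'|\asymp\lambda$ and $|\Phi-\tilde c|\asymp\tilde L$. By \eqref{area} and \eqref{tail},
\begin{align*}
\iint_{\mathcal A}\big(|f_a|^2e^{-2M}+|f_a^*|^2e^{2M}\big)dA&\lesssim L\|f_a\|^2,\\
\iint_{\mathcal A}\big(|\tilde f_b\circ\Phi|^2e^{-2M}+|\tilde f_b^*\circ\Phi|^2e^{2M}\big)dA&\lesssim\lambda^{-1}L\,\eta^{2\gamma}\|\tilde f_b\|^2 .
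\end{align*}
Here $\gamma$ is the exponent for $\tilde\Pi$, and $\|\tilde f_b\|$ is the norm in $L^2(\tilde E)$. Cauchy's formula and the Cauchy--Schwarz inequality give
\[
|Z_{a,3-b}'(c)|\lesssim L^{-3}\iint_{\mathcal A}|Z_{a,3-b}|\,dA\lesssim\eta^\gamma\lambda^{1/2}\|f_a\|\,\|\tilde f_b\|.
\]
We read this off with property (d) of the RH problem. The choice $a=b$ gives
\[
\|f_a\|^2=\lambda\|\tilde f_a\|^2(1+O(\eta^\gamma)).
\]
The choice $(a,b)=(1,2)$ then gives $|p(c)-\lambda\tilde p(\tilde c)|\lesssim\eta^\gamma\|f_1\|\|f_2\|$. Hence $T=\lambda^2\tilde T(1+O(\eta^\gamma))$. By \eqref{diffid} and \eqref{Mpp}, the ratio of the two derivatives is $1+O(\eta^\gamma)$. The claim follows from \eqref{upper}.
\end{proof}

\section{Proofs of Theorems \ref{thm1}--\ref{thm3} and Corollary \ref{cor}}\label{s6}
\subsection{Proof of Theorem \ref{thm1}}
For finite combs, $R$ is decreasing in each height by Proposition \ref{diff}. By Lemma \ref{cont} it is continuous down to height zero, and it vanishes when there are no slits. In general, keep only the first $n$ base points of $\Pi$ in both combs, and let $n\to\infty$ using Lemma \ref{cont}. \qed

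\subsection{Proof of Theorem \ref{thm2}}
Homogeneity is invariant under dilation, so we may take $r=1$. By Lemma \ref{open}, all subcombs of $\Pi$ are $\kappa$-open with $\kappa=\varepsilon/2\pi$. By Lemma \ref{cont}, it suffices to treat the finite combs $\Pi^{(n)}$ with constants independent of $n$.

To prove \eqref{two}, let $\Pi_y$ be the comb with heights $\min(h_j,y)$. As $y$ increases, every growing slit is a tallest one. Proposition \ref{size} gives
\[
-\frac d{dy}R(\Pi_y)\asymp\frac{\#\{j:h_j>y\}}{1+y}
\]
for all but finitely many $y$. Integrating over $y>0$ gives \eqref{two}.

To prove \eqref{comp}, add the slits one at a time. Let $\Pi_{j,y}$ consist of the first $j-1$ slits and a slit of height $y$ at $u_j$. Compare it with the comb that has only this last slit. Propositions \ref{size} and \ref{local} give
\begin{equation}\label{integrand}
\Big|\frac d{dy}R(\Pi_{j,y})-\psi'(y)\Big|\lesssim\frac1{1+y}\min\Big\{1,\Big(\frac{1+y}{\delta_j}\Big)^{1/2}\Big\}\le\min\{1,(y\delta_j)^{-1/2}\}.
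\end{equation}
Integrating over $0<y<h_j$ yields
\begin{equation}\label{step}
\big|R(\Pi^{(j)})-R(\Pi^{(j-1)})-\psi(h_j)\big|\lesssim\min\{h_j,(h_j/\delta_j)^{1/2}\}.
\end{equation}
Summing over $j$ gives \eqref{comp}.

Finally, $h_j\lesssim\delta_j$ by Lemma \ref{open}(c), and $\psi(s)=-\frac14\log(1+s)+O(\min(1,s))$ by \eqref{dyson}. So \eqref{main} follows from \eqref{comp}. \qed

\subsection{Proof of Theorem \ref{thm3}}
We first show that, in finite genus, the derivative \eqref{diffid} is asymptotically a function of the phases.

\begin{lemma}\label{limit}
Fix a finite comb $\Pi$ and an index $j$. Suppose that $r_\nu\to+\infty$ and that $e^{2ir_\nu(u_m-u_j)}$ converges for every $m$. Then $\partial_{h_j}[R(r_\nu\Pi)]$ converges.
\end{lemma}
\begin{proof}
Translate so that $u_j=0$. Extend $k$ to $\C_-$ by $k(\bar z)=-\overline{k(z)}$. Then $\im k=M$ in both half-planes, and $k$ is analytic across $I_j$. Let $\Psi_r(z)$ be the matrix $\Psi$ of the set $rU$, normalized at $rc$ and evaluated at $rz$. Put
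\[
N_r(z)=e^{-irk(c)\sigma_3}\,\Psi_r(z)\,e^{irk(z)\sigma_3}.
\]
Then $\det N_r=1$ and $N_r(c)=I$. Since $k'(c)=0$, Proposition \ref{diff} becomes
\[
\partial_{h_j}[R(r\Pi)]=-\frac{\tr N_r'(c)^2}{2|M''(c)|}.
\]
By \eqref{norms}, \eqref{tt} and \eqref{fsize}, the functions $N_r/(z\pm i)$ are bounded in $H^2(\C_\pm)$ for large $r$. Along a subsequence of $r_\nu$ they converge weakly. The convergence is locally uniform off $\R$ and near $c$. It suffices to prove that the limit $N$ does not depend on the subsequence.

On $I_m$ we have $N_{r,+}=N_{r,-}e^{2iru_m\sigma_3}$, and this relation passes to the limit. On $E$ we have $k_-=-k_+$, and the columns of $N_r$ satisfy
\[
2\pi iN^{(1)}_{r,+}=N^{(2)}_{r,+}e^{2irk_+}-N^{(2)}_{r,-},\qquad
2\pi iN^{(1)}_{r,-}=N^{(2)}_{r,+}-N^{(2)}_{r,-}e^{2irk_-}.
\]
The functions $N_r^{(2)}e^{2irk}/(z\pm i)$ are bounded in $H^2(\C_\pm)$ and tend to zero pointwise. So their boundary values tend to zero weakly. Hence
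\[
N_+=N_-\begin{pmatrix}0&2\pi i\\-1/(2\pi i)&0\end{pmatrix}\qquad\text{on }E.
\]
If $\hat N$ is another limit, then $N\hat N^{-1}/(z\pm i)^2\in H^1(\C_\pm)$, and the two boundary values of $N\hat N^{-1}$ agree almost everywhere on $\R$. So $N\hat N^{-1}$ is entire and therefore constant. At $c$ it equals $I$.
\end{proof}

Define
\[
\mathcal E_n(r)=R(r\Pi^{(n)})-\sum_{j\le n}\psi(rh_j)=\sum_{j\le n}\int_0^{h_j}\frac d{dy}\big[R(r\Pi_{j,y})-\psi(ry)\big]\,dy .
\]
By \eqref{integrand} applied to $r\Pi$, the $j$th integrand is $O((y\delta_j)^{-1/2})$ uniformly in $r$. Let $\xi(r)=(e^{2ir(u_m-u_1)})_{m\le n}$. By Lemma \ref{limit} and dominated convergence, $\mathcal E_n(r_\nu)$ converges whenever $r_\nu\to+\infty$ and $\xi(r_\nu)$ converges.

Interlacing two such sequences shows that the limit depends only on $\lim\xi(r_\nu)$. Every point in the closure of $\xi(\R)$ is such a limit, so we obtain a function on this compact torus. A diagonal argument shows that it is continuous. Let $\Theta_n(r)$ be its value at $\xi(r)$. Then $\Theta_n$ is uniformly almost periodic, and $\mathcal E_n(r)-\Theta_n(r)\to0$ by compactness.

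By \eqref{DIZ} and \eqref{dyson}, the increments of $\mathcal E_n(r)-\log\theta_n(rV_n)$ over intervals of any fixed length tend to zero. The same is then true of the almost periodic function $\Theta_n(r)-\log\theta_n(rV_n)$. This function is therefore a constant $C_n$.

By \eqref{step} and Lemma \ref{cont},
\[
\sup_{r>0}\Big|R(r\Pi)-\sum_j\psi(rh_j)-\mathcal E_n(r)\Big|\lesssim\sum_{j>n}(h_j/\delta_j)^{1/2}\longrightarrow0 .
\]
For an almost periodic function, the supremum of the modulus equals its upper limit at $+\infty$. Hence $\sup|\Theta_n-\Theta_m|\le\sup|\mathcal E_n-\mathcal E_m|$. So $\Theta_n$ converges uniformly to an almost periodic function $\Theta$, and the theorem follows. \qed

\subsection{Proof of Corollary \ref{cor}}
Part (a) follows from \eqref{main}, because
\[
\sum_j\log(1+rh_j)=\frac{\log^2r}{2\log(1/q)}+O(\log r),\qquad\sum_j\min(1,rh_j)=O(\log r).
\]

In part (b), for every $\eta>0$ the right-hand side of \eqref{comp} is at most
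\[
O_\eta(1)+C\sum_j\min(rh_j,\eta)=O_\eta(1)+O(\eta^{1-D}r^D).
\]
So it is $o(r^D)$. Since $\psi$ is monotone, $\sum_j\psi(rh_j)$ is asymptotic to $\int_0^\infty\psi(arx^{-1/D})\,dx$. The substitution $s=arx^{-1/D}$ gives the claim.

In part (c), take $\gamma<D$ in Proposition \ref{local}, and let $r\ge1$. Deleting the central slit changes $R(r\Pi)$ by $O(\log(2+r))$, by \eqref{upper}. What remains is two translates of $r\Pi/3$, whose base points are at distance at least $r/3$ from each other. Grow the slits of the second copy one at a time, once with the first copy present and once without it. Proposition \ref{local} and Lemma \ref{cont} give
\[
|R(r\Pi)-2R(r\Pi/3)|\lesssim\log(2+r)+r^{-\gamma}\sum_{n\ge1}2^n\min\{r3^{-n},(r3^{-n})^\gamma\}\lesssim r^{D-\gamma}.
\]
Thus $g(r)=-r^{-D}R(r\Pi)$ satisfies $g(r)-g(r/3)=O(r^{-\gamma})$. The limit $G(\log r)=\lim_ng(3^nr)$ exists locally uniformly, and $g(r)=G(\log r)+O(r^{-\gamma})$. The function $G$ is continuous and periodic, and it is positive by \eqref{two}. \qed

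\appendix
\section{Examples of homogeneous combs}\label{app}
\begin{lemma}\label{iso}
If $|u_i-u_j|\ge4\max(h_i,h_j)$ for all $i\ne j$, then $E$ is homogeneous with an absolute constant.
\end{lemma}
\begin{proof}
The half-disks $B_j=\{w\in\C_+:|w-u_j|<2h_j\}$ are disjoint, and the half-annuli $h_j<|w-u_j|<3h_j$ contain no slit. Hence $\omega_\Pi\ge\kappa$ on each semicircle $|w-u_j|=2h_j$, for an absolute constant $\kappa\in(0,1)$. By the strong Markov property, the same bound holds everywhere outside $\bigcup_jB_j$.

If $|u-u_j|\ge2h_j$ for all $j$, join $u$ to $\infty$ vertically. If $0<|u-u_j|<2h_j$, first move away from $u_j$, staying so close to the real axis that $\omega_\Pi\ge\kappa$. On reaching the line $\re w=u_j\pm2h_j$, continue vertically. So $\Pi$ is $\kappa$-open, and Lemma \ref{open}(b) applies.
\end{proof}

The lemma applies to the Cantor comb of Corollary \ref{cor}(c). It also applies to $u_j=q^j$, $h_j=\frac{1-q}4q^j$, which gives case (a).

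For case (b), take $u_j=j^{-b}$ and $h_j=aj^{-1/D}$, with $0<b<1/D-1$ and $a$ small. Then $h_j/\delta_j\asymp j^{b+1-1/D}\to0$. If $1/D>b+3$, this comb also satisfies the hypothesis of Theorem \ref{thm3}.

\end{document}
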